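# Rigidity of Cherry maps in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two smooth Cherry maps over the same interval exchange transformation of bounded type, with the same exponents, are $C^{1+\alpha}$ conjugate on their Cantor sets, provided the exponents exceed an absolute constant. The genus is arbitrary and no other invariant is needed. We also prove that the geometry is bounded as soon as the exponents exceed $2$.

## 1. Introduction

The rigidity theory of one-dimensional dynamics asks when a topological conjugacy is forced to be smooth. It began with Herman's theorem on circle diffeomorphisms [12]. De Faria and de Melo [4] proved the analogue for real-analytic critical circle maps of bounded type, by complex methods. Their theorem has since been extended to all rotation numbers and to finite smoothness [20], [13], [11], and to exponents close to odd integers [9]. In all these results the combinatorics is that of a rotation, so they concern foliations of the torus.

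In higher genus, rotations are replaced by interval exchange transformations, and the known theory concerns maps without critical points. Local conjugacy classes were studied by Marmi, Moussa and Yoccoz [14] and by Ghazouani [5]; see also [8]. Ghazouani and Ulcigrai [6] proved global rigidity in genus two. For maps with singularities of power type we know of no rigidity theorem, and no *a priori* bounds, beyond genus one.

In this paper we obtain both, in every genus, for *Cherry maps*. These are the return maps of surface flows with sinks and smoothly linearizable saddles [2], [16]. One gets such a flow from a minimal one by replacing each singularity with a sink surrounded by saddles. The return map is undefined on finitely many arcs, which fall into the sinks. At the ends of these arcs it behaves like $|x|^r$, where $r$ is the ratio of the contraction rate to the expansion rate of a saddle. The points that never fall into a sink form a set $K$. Precise definitions are in §2.

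**Theorem 1.1.** *There is an absolute constant $r_0$ with the following property. Let $f$ and $\tilde f$ be Cherry maps over the same interval exchange transformation of bounded type. Suppose they have the same exponents at corresponding ends, all at least $r_0$. Then the conjugacy $K\to\tilde K$ extends to a $C^{1+\alpha}$ diffeomorphism of the circle, for some $\alpha>0$.*

The constant $r_0$ depends neither on the genus nor on the combinatorics, and the exponents need not be integers. In particular, the Hausdorff dimension and the asymptotic scaling ratios of $K$ are universal. The first step of the proof holds in a larger range.

**Theorem 1.2.** *If all the exponents of a Cherry map of bounded type are greater than $2$, then $K$ is a Cantor set with bounded geometry.*

The number $2$ is sharp. In genus one the transition at $r=2$ was found by Graczyk, Jonker, Świątek, Tangerman and Veerman [10]. See [15], [18] for the degenerate side, and [7] for related results on maps with breaks.

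The paper is organized as follows. In §3 we prove Theorem 1.2. Pulling back a thin annulus around a critical value produces two annuli, each $r$ times less degenerate, and we exploit the inequality $2/r<1$. This count is in the spirit of Thurston's obstruction matrices [3].

In §4 we introduce the main tool, the relative entropy of the Liouville measure [1] with respect to its pull-back by a homeomorphism. Its quadratic part is the Weil–Petersson metric, as for the Liouville action of [19]. We show that taking $r$-th roots strictly decreases this entropy. This replaces the Schwarz lemma, which is not available for real exponents.

In §5 we extend the conjugacy to the gaps of $K$. In §6 we balance the entropy lost at the singularities against the entropy that enters at a given scale. This bounds the deviation of the conjugacy from linearity at all deeper scales by its deviation near the given one. Exponential decay and Theorem 1.1 follow in §7.

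We expect Theorem 1.1 to hold for all exponents greater than $2$, but we do not prove this. We have not computed $r_0$, and we do not treat unbounded type.

## 2. Preliminaries

We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. Outside §4, constants may depend on the maps but never on the scale. An arc $I$ is *well inside* an arc $Y$ if both components of $Y\setminus I$ have length $\gtrsim|I|$. The Schwarzian derivative of $f$ is $Sf$.

### Interval exchanges

Let $T$ be an exchange of $d\ge1$ arcs of $\mathbb R/\mathbb Z$, with endpoints $u_1,\dots,u_d$. Let $u'_1,\dots,u'_d$ be the endpoints of the image arcs. We say that $T$ has *bounded type* if there is $C$ such that, for all $N\ge1$:

- **[B1]** the points $T^{-j}u_i$ and $T^ju'_i$, for $0\le j<N$, are at mutual distances at least $1/CN$;
- **[B2]** every orbit segment with $N$ points is $C/N$-dense and $1/CN$-separated.

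Rotations of bounded type have these properties. So do the exchanges induced by orientable pseudo-Anosov foliations, which exist in every genus.

### Cherry maps

Let $U_1,\dots,U_d$ be open arcs with disjoint closures, called the *flat arcs*. Their $2d$ endpoints are the *ends*. A *Cherry map over $T$* is a map $f$, defined off the flat arcs, with the following properties.

- It sends each complementary arc onto an arc by an increasing homeomorphism, which is a $C^\infty$ diffeomorphism in the interior. The images tile the circle. Their endpoints are the *critical values*.
- There are $C^\infty$ charts at the ends and at the critical values in which $f$ is $x\mapsto\pm|x|^{r_e}$ near each end $e$. Here $r_e>1$ is the *exponent* at $e$.
- There is a continuous monotone map $\Pi$ of degree one with $\Pi(U_i)=u_i$ and $\Pi\circ f=T\circ\Pi$ on each branch.

After a smooth conjugacy we may assume that $|f(x)-f(e)|=|x-e|^{r_e}$ near each end. The ends correspond bijectively to the sides of the critical values.

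**Proposition 2.1.** *For every $T$ of bounded type and every choice of exponents, there is a Cherry map over $T$.*

*Proof.* Fix the flat arcs. On each complementary arc fix a homeomorphism onto $[0,1]$ with the prescribed powers at the ends. Composing with affine maps gives a family $f_y$, parametrized by the critical values $y$, with $Df_y\le C$.

Given $\varepsilon>0$, consider the nondecreasing degree one maps $\gamma$ whose jump at $u_i$ covers $U_i$ and whose jump at $T^{-k}u_i$ is at least $C^{-k}|U_i|$. We impose the last condition until one of these orbits first comes within $\varepsilon$ of some $u'_j$. Such maps form a compact convex subset of $L^1$.

Let $y_j$ be the mean of $\gamma$ over the $\varepsilon$-neighborhood of $u'_j$. Send $\gamma$ to $f_y^{-1}\circ\gamma\circ T$, truncating the values that fall outside the image of the relevant branch. Schauder's theorem gives a fixed point. As $\varepsilon\to0$, a subsequence converges to a strictly increasing $\gamma$ with $f_y\circ\gamma=\gamma\circ T$ almost everywhere. Take $\Pi=\gamma^{-1}$. ∎

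### Gaps and cylinders

A *gap of depth $k$* is an arc $f^{-k}(U_i)$, and $K$ is the complement of all the gaps. An arc is *$N$-deep* if it meets no gap of depth less than $N$. A maximal $N$-deep arc is a *cylinder of depth $N$*. Put $\mu(I)=|\Pi(I)|$.

By [B1] and [B2], a cylinder of depth $N$ has $\mu$-length $\asymp1/N$. Moreover:

(2.1) *A gap of depth $k$ is at $\mu$-distance $\gtrsim1/(k+1)$ from the critical values and from the other gaps of depth at most $k$.*

We say that $K$ has *bounded geometry* if, for every cylinder $I$, the shallowest gap in $I$ and the two cylinders into which it cuts $I$ all have length $\asymp|I|$.

### The Koebe principle

Let $Y_0,\dots,Y_k$ be arcs with bounded intersection multiplicity, each mapped onto the next by a branch of $f$. Suppose $I\subset Y_0$ and $f^k(I)$ is well inside $Y_k$. Then $I$ is well inside $Y_0$, and $f^k$ has bounded distortion on $I$. This is the standard consequence of the cross-ratio inequality [17, Ch. IV], which applies because $Sf<0$ near the ends.

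The chain rule for $S$ then shows that the affinely rescaled map $f^k|I$ is bounded in every $C^j$.

## 3. Bounded geometry

We first obtain space around deep arcs, by a version of the usual smallest interval argument.

**Lemma 3.1.** *Let $f^k$ be defined on $I$, and let $f^k(I)$ be well inside an arc $Y$ with $k\mu(Y)\lesssim1$. Then $I$ is well inside an arc $Y_0$ with $\mu(Y_0)\le\mu(Y)$. If one side of $Y\setminus f^k(I)$ lies in a gap, the same side of $Y_0\setminus I$ lies in the preimage of that gap. Moreover, $f^k|I$ is a composition of boundedly many maps, each of which has bounded distortion or is a single iterate of $f$.*

*Proof.* Put $Y_k=Y$. Given $Y_{i+1}$, remove the part separated from $f^{i+1}(I)$ by a critical value, and pull back the rest. If something was removed, the resulting arc stops at an end; we then adjoin the flat arc at that end and call the step a cut. This defines $Y_i$.

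All the $Y_i$ lie within $\mu$-distance $\mu(Y)$ of one orbit. By [B2], their multiplicity and the number of cuts are bounded. Between cuts we apply the Koebe principle. At a cut, one side contains a flat arc, and the relative size of the other side stays bounded below because $f$ is a power. ∎

**Lemma 3.2.**

(a) *Every $N$-deep arc is well inside an arc of $\mu$-length $\lesssim1/N$.*

(b) *Let $I$ be adjacent to a gap $G$ of depth $k\lesssim N$, and suppose that $f^k(I)$ is defined and $N$-deep. Then $|G|\gtrsim|I|$.*

(c) *If, in addition, $I=X\cup G'$ with $X$ adjacent to $G$, then*
$$1+\frac{|G'|}{|X|}\lesssim1+\frac{|f^kG'|}{|f^kX|}.$$

*Proof.* Let $I_0$ be the shortest cylinder of depth $\lfloor cN\rfloor$, with $c$ small. It is well inside the arc $Y$ spanned by its two neighbors. By [B2], any $N$-deep arc is mapped into $I_0$ in fewer than $N$ steps. Lemma 3.1 gives (a).

For (b), apply Lemma 3.1 to $f^k(I)$, with the flat arc $f^k(G)$ as space on one side and the space given by (a) on the other.

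For (c), use the decomposition in Lemma 3.1. A single power map decreases $1+|G'|/|X|$ by at most a bounded factor, on whichever side the end lies. ∎

Fix one side of a critical value $v$. For a gap $G$ on that side, let $\delta(G)$ be its $\mu$-distance to $v$, and put
$$x(G)=\log\Big(1+\frac{|G|}{\operatorname{dist}(v,G)}\Big).$$
This is the length of $G$ in the coordinate $\log|y-v|$.

**Proposition 3.3.** *If $r=\min r_e>2$, then $x(G)\lesssim1$.*

*Proof.* Only small $\delta(G)$ matter. Call $G$ *principal* if its depth is at most $A/\delta(G)$, where $A$ is a large constant. By (2.1), each dyadic range of $\delta$ contains boundedly many principal gaps.

An arc between consecutive principal gaps, at $\mu$-distance $\delta$ from $v$, is $(cA/\delta)$-deep. For $A$ large, the space given by Lemma 3.2(a) does not reach $v$. Such an arc therefore has bounded logarithmic length. In particular $x(G)\lesssim1$ if $G$ is not principal.

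Let $G$ be principal, and put $\delta=\delta(G)$. We compare it with the other side of $v$, again in the coordinate $\log|y-v|$.

- By Lemma 3.2(a), the part of the other side within $\mu$-distance $\delta/C$ of $v$ has length $\lesssim\operatorname{dist}(v,G)$, if $C$ is large.
- By the same lemma applied to $G$, the length $|G|$ is $\lesssim\operatorname{dist}(v,G)$ plus the length of the part of the other side within $\mu$-distance $C\delta$.

So, up to a set of bounded length, the logarithmic range of $G$ is covered by those of the boundedly many principal gaps $G'$ on the other side with $\delta(G')\asymp\delta$. Let $X$ be the arc between $G$ and $G'$. Estimating each overlap, we get
$$x(G)\le C+\sum_{G'}o(G,G'),\qquad o(G,G')=\log\Big(1+\frac{\min(|G|,|G'|)}{|X|}\Big).\tag{3.1}$$

Let $G''$ be the shallowest gap in $G\cup X\cup G'$, and let $k\lesssim1/\delta$ be its depth. By (2.1), the parts on either side of $G''$ are still $(c/\delta)$-deep after $k$ steps.

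If $G''\subset X$, Lemma 3.2(b) gives $|X|\gtrsim|G|$, so $o(G,G')\lesssim1$. Otherwise $G''$ is one of the two gaps, say $G$. Then $f^k(X)$ is adjacent to an end, and Lemma 3.2(c) gives
$$o(G,G')\le C+\frac1r\,x(\hat G),\qquad\hat G=f^{k+1}(G').\tag{3.2}$$
Here $\hat G$ is seen from the image of that end, and $\delta(\hat G)=\delta(G)+\delta(G')$.

The gap $\hat G$ determines the pair $\{G,G'\}$. Indeed, $f^k(X)$ is determined by $\hat G$, and $X$ is the first of its pull-backs that has a critical value in its interior.

Thus the vector $x$, indexed by the principal gaps, satisfies $x\le C+Bx$ for a nonnegative matrix $B$. Each $\hat G$ occurs in at most two of the inequalities (3.1), so the column sums of $B$ are at most $2/r$. Also $B_{G\hat G}=0$ unless $(1+c)\delta(G)\le\delta(\hat G)\le C\delta(G)$. Hence each row of $B^j$ has $O(j+1)$ nonzero entries, each at most $(2/r)^j$, and any given row vanishes for large $j$. Therefore $x(G)\lesssim\sum_j(j+1)(2/r)^j$. ∎

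*Proof of Theorem 1.2.* Let $I$ be a small cylinder, cut by its shallowest gap $G$ into $I'$ and $I''$. Let $N$ be the depth of $G$. By (2.1) and Lemma 3.2(b), we have $|G|\gtrsim|I'|,|I''|$.

Let $k<N$ be the depth of the other gap adjacent to $I'$. The arc $f^k(I'\cup G)$ is adjacent to an end and is $cN$-deep. Lemma 3.2(c) and Proposition 3.3 give $|G|\lesssim|I'|$. The same argument applies to $I''$. ∎

We record some consequences. Say that a cylinder or gap has *level $n$* if its depth is $\asymp2^n$.

- A cylinder of level $m$ inside a cylinder of level $n$ has relative length between $cC^{n-m}$ and $C\lambda_0^{m-n}$, for some $\lambda_0<1$.
- The gaps adjacent to a cylinder $I$ have length $\gtrsim|I|$, and length $\asymp|I|$ if they have the same level as $I$.
- Two such maps over $T$ are conjugate on their Cantor sets by an order-preserving quasisymmetric homeomorphism.

## 4. The Liouville entropy

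In this section constants are absolute unless we say otherwise. We use the convex functions
$$\Phi(m)=m-1-\log m,\qquad\Theta(m)=m^2-1-2\log m,\qquad\Lambda(z)=\sqrt{1+z^2}-1.$$
For a $C^3$ diffeomorphism $h$ of the projective line, put
$$m(x,y)=\frac{h(x)-h(y)}{x-y},\qquad J_h=\frac{h'(x)h'(y)}{m(x,y)^2},\qquad\mathcal E(h)=-\iint\log J_h\,\frac{dx\,dy}{(x-y)^2}.$$
The integral converges absolutely. It is unchanged when $h$ is composed on either side with a Möbius map.

### Logarithmic coordinates

Suppose $h$ fixes $0$ and $\infty$. Write $h(e^t)=e^{H(t)}$ and $h(-e^t)=-e^{G(t)}$. The functions $p=H-\mathrm{id}$ and $q=G-\mathrm{id}$ have the same limits at $\pm\infty$. Put
$$\mathsf s(\Delta)=\frac1{4\sinh^2(\Delta/2)},\qquad\mathsf c(\Delta)=\frac1{4\cosh^2(\Delta/2)},\qquad m_\Delta(t)=\frac{H(t+\Delta)-H(t)}\Delta,$$
$$\Psi_\Delta(m)=(m-1)\Delta\coth\frac\Delta2-2\log\frac{\sinh(m\Delta/2)}{\sinh(\Delta/2)},$$
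$$B_\Delta(z)=2\log\frac{\cosh((\Delta+z)/2)}{\cosh(\Delta/2)}-z\tanh\frac\Delta2.$$
With $\kappa=\int\Phi(H')\,dt$, define
$$D(H)=2\kappa+\int_{\mathbb R}\mathsf s(\Delta)\Big(2\kappa-\int\Psi_\Delta(m_\Delta(t))\,dt\Big)d\Delta,$$
$$M(H,G)=\iint\mathsf c(a-b)\,B_{a-b}\big(p(a)-q(b)\big)\,da\,db.$$

**Lemma 4.1.** *We have $\mathcal E(h)=D(H)+D(G)+2M(H,G)$, and all three terms are nonnegative.*

*Proof.* For pairs of positive points the measure is $\mathsf s(a-b)\,da\,db$, and
$$J_h=H'(a)H'(b)\frac{\sinh^2((a-b)/2)}{\sinh^2((H(a)-H(b))/2)}.$$
For pairs of opposite sign, replace $\mathsf s$ by $\mathsf c$, $\sinh$ by $\cosh$, and $H(b)$ by $G(b)$. Since $\int\mathsf c=1$, the stated formula is $\mathcal E(h)$ with the terms linear in $p$ and $q$ removed.

Let $\ell=\int p'=\int q'$. We have
$$\int\mathsf s(\Delta)\big(\Delta\coth(\Delta/2)-2\big)d\Delta=\int\mathsf c(\Delta)\,\Delta\tanh(\Delta/2)\,d\Delta=1.$$
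So the linear terms add up to $\ell+\ell+2(\ell-2\ell)=0$.

Convexity gives $0\le B_\Delta(z)\lesssim\Lambda(z)$. Put $\zeta(x)=x^2/\sinh^2x\le1$. Then
$$\Psi_\Delta''(m)=2\zeta(m\Delta/2)/m^2,\tag{4.1}$$
so $0\le\Psi_\Delta\le2\Phi$. By Jensen's inequality $\int\Phi(m_\Delta)\le\kappa$. Hence $D\ge0$. ∎

For an arc $W$, send $W$ and $h(W)$ to $(0,\infty)$ by Möbius maps and put $D_W(h)=D(H)$. This depends only on $h|W$, and Lemma 4.1 gives
$$\mathcal E(h)\ge D_W(h).\tag{4.2}$$

We also need an upper bound. With $y=G'$,
$$D(G)\lesssim\int\mathfrak d(y,y')\,dt,\qquad\mathfrak d(y,y')=\Phi(y)+\Big(\frac{y'}y\Big)^2+\int_0^1\frac{\Lambda(\Delta(y-1))}{\Delta^2}\,d\Delta.\tag{4.3}$$
Indeed, the range $|\Delta|\ge1$ contributes $O(\kappa)$. For $|\Delta|\le1$, write
$$2\kappa-\int\Psi_\Delta(m_\Delta)=2\Big(\kappa-\int\Phi(m_\Delta)\Big)+\int(2\Phi-\Psi_\Delta)(m_\Delta).$$
On any interval, the logarithm of the mean of $y$ exceeds the mean of $\log y$ by at most $(\operatorname{osc}\log y)^2$. So the first term is $\lesssim\Delta^2\int(y'/y)^2$. By (4.1) we have $2\Phi-\Psi_\Delta\lesssim\Lambda(\Delta(m-1))$, and Jensen's inequality handles the second term.

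### Taking roots

Pulling back by $x\mapsto x^r$ replaces $H$ by $H_\nu(t)=\nu H(t/\nu)$, where $\nu=1/r$. Put
$$R(H)=\int_0^2\!\!\int\Big(\Phi(m_\Delta)+\frac{\Lambda(\Delta(m_\Delta-1))}{\Delta^2}\Big)dt\,d\Delta.$$

**Lemma 4.2.** *If $\nu\le1/2$, then $D(H)-D(H_\nu)\ge cR(H)$.*

*Proof.* Put $\mathsf s_\nu(\Delta)=\nu^2\mathsf s(\nu\Delta)=\zeta(\nu\Delta/2)/\Delta^2$. Then $\int(\mathsf s-\mathsf s_\nu)=\nu-1$, so the terms in $\kappa$ cancel, and
$$D(H)-D(H_\nu)=\iint\Gamma_\Delta(m_\Delta(t))\,dt\,d\Delta,\qquad\Gamma_\Delta=\mathsf s_\nu(\Delta)\Psi_{\nu\Delta}-\mathsf s(\Delta)\Psi_\Delta.$$
The function $\Gamma_\Delta$ and its derivative vanish at $m=1$. With $x=|\Delta|/2$, formula (4.1) gives
$$\Gamma_\Delta''(m)=\frac2{m^2\Delta^2}\Big(\zeta(\nu x)\zeta(\nu mx)-\zeta(x)\zeta(mx)\Big).$$
This is positive, because $\zeta$ is decreasing. Hence $\Gamma_\Delta\ge0$.

If $x\le1$ and $mx\le2$, the bracket is $\gtrsim x^2(1+m^2)$, so $\Gamma_\Delta\gtrsim\Theta$ in that range. For larger $m$, convexity gives $\Gamma_\Delta(m)\gtrsim(m-1)/|\Delta|$. These bounds dominate the integrand of $R$. ∎

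The root is defined on one side of an end only. We fill in the other side by convolution with $\varrho(t)=1/(\pi\cosh t)$. For large $r$ this costs less than we have gained.

**Proposition 4.3.** *There is an absolute constant $r_0\ge6$ such that the following holds for $\nu\le1/r_0$. Let $G=\varrho*H_\nu+\eta$. Suppose that $G'$ and $(\varrho*H_\nu)'$ lie in $[1/A,A]$, and that their derivatives are bounded by $A$. Then*
$$D(H_\nu)+D(G)+2M(H_\nu,G)\le D(H)-cR(H)+C_A\int(\eta^2+\eta'^2+\eta''^2).$$

*Proof.* Let $\bar m_\delta$ be the slopes of $H_\nu$, and put $\bar p=H_\nu-\mathrm{id}$ and $F(\delta)=\int\Phi(\bar m_\delta)\,dt$. Then $\int_0^{2\nu}F\le\nu^2R(H)$. By Jensen's inequality, $F(j\delta)\le F(\delta)$ for every positive integer $j$. Hence $\int_0^XF\lesssim(X+\nu)\nu R(H)$, and
$$\int_0^\infty e^{-\delta/4}F(\delta)\,d\delta\lesssim\nu R(H).\tag{4.4}$$
Note also that
$$\int\Lambda\big(\bar p(t+\delta)-\bar p(t)\big)dt\lesssim(1+\delta^2)F(|\delta|).\tag{4.5}$$

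Suppose first that $\eta=0$, and put $y=G'$. We bound each term by $C\nu R(H)$.

- The difference $\bar p(a)-(\varrho*\bar p)(b)$ is an average of increments of $\bar p$. So Jensen's inequality, (4.4) and (4.5) bound $M(H_\nu,G)$. They also bound $\int\Lambda(y')$, since $y'=\varrho''*\bar p$ and $\int\varrho''=0$.
- The function $y$ is an average of translates of the $\bar m_\delta$, with weight $-\frac\delta2\varrho'(\frac\delta2)\,d\delta$. So (4.4) bounds $\int\Phi(y)$.
- Since $|y'|\le y$, we have $(y'/y)^2\lesssim\Phi(y)+\Lambda(y')$.
- Where $y$ is less than a large absolute constant, the last term of $\mathfrak d$ is $\lesssim\Phi(y)$. Elsewhere $y-1\lesssim\varrho*(\bar m_{\nu\Delta}-1)$ for every $\Delta\le1$. Jensen's inequality then bounds that term by $\nu$ times the second part of $R(H)$.

For general $\eta$, we use $\Lambda(z+\eta)\lesssim\Lambda(z)+\eta^2$. Since $\mathfrak d$ is smooth and nonnegative, $|\nabla\mathfrak d|^2\le C_A\mathfrak d$ on the relevant compact set. Hence $\mathfrak d(z+z')\le2\mathfrak d(z)+C_A|z'|^2$ there.

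By (4.3), we conclude that $D(G)+2M(H_\nu,G)$ is at most $C\nu R(H)$ plus the stated error, with $C$ absolute. Now apply Lemma 4.2 and take $\nu$ small. ∎

### Smooth changes

The next two lemmas say that smooth operations change $\mathcal E$ only by terms of lower order. Their constants depend on the bounds in the hypotheses. For an arc $W$ put
$$\|h\|_W^2=\iint_{W\times W}\Theta(m(x,y))\,dx\,dy+\int_W|h(x)-x|^2dx.$$

**Lemma 4.4.** *Let $W'$ be well inside $W$, and $h_0(W')$ well inside $h_0(W)$, all four arcs having length $\asymp1$ and lying at bounded distance from $0$. Suppose that $h_0=h_1$ and $k_0=k_1$ off $W'$, and that $k_i=h_i$ on $W$. Then*
$$|\mathcal E(h_1)-\mathcal E(h_0)-\mathcal E(k_1)+\mathcal E(k_0)|\lesssim\int_{W'}|h_1-h_0|\,dx\int_{\mathbb R\setminus W}\frac{\min(1,|h_0-k_0|)}{1+y^2}\,dy.$$

*Proof.* The derivative terms cancel pointwise, and so do all pairs except those with one point $x\in W'$ and one point $y\notin W$. For these the integrand is a multiple of the difference between the values of
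$$Y\mapsto\log\frac{h_1(x)-Y}{h_0(x)-Y}$$
at $h_0(y)$ and at $k_0(y)$. This function and its derivative are $O(|h_1(x)-h_0(x)|)$. ∎

In particular, $\mathcal E$ is additive on maps with separated supports, up to a quadratic error.

**Lemma 4.5.** *Let $h,\phi,\tilde\phi$ be the identity outside an arc well inside $W$. Suppose $\phi^{\pm1}$ and $\tilde\phi^{\pm1}$ are bounded in $C^6$. Then*
$$|\mathcal E(\tilde\phi\circ h\circ\phi^{-1})-\mathcal E(h)|\lesssim\|h\|_W^2+\|\tilde\phi-\phi\|_{C^6}^2.$$

*Proof.* Put $\beta=(J_\phi-1)/(x-y)^2$ and $L=(\log J_\phi)/(x-y)^2$, and define $\tilde L$ likewise from $\tilde\phi$. These kernels are bounded in $C^2$, vanish when both variables are outside $W$, and decay quadratically in each variable. Moreover $\int\beta(x,y)\,dy=0$. The chain rule for $J$ and a change of variables show that the difference equals
$$\iint\Big(2\beta\log m-J_\phi\,\tilde L(h(x),h(y))\,m^2+J_\phi L\Big)dx\,dy.$$

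Expand the integrand at $h=\mathrm{id}$, $\tilde\phi=\phi$. The remainder after the linear terms is bounded as claimed, since $(m-1)^2+\Phi(m)\lesssim\Theta(m)$. The constant and linear terms integrate to zero. Indeed, both entropies are nonnegative and vanish at that point, so they are of second order along any smooth one-parameter family. ∎

## 5. The extended conjugacy

From now on $f$ and $\tilde f$ are as in Theorem 1.1, and $h:K\to\tilde K$ is the conjugacy.

At an end $e$ we use the coordinate $t=\log|x-e|$ on both sides, and likewise for $\tilde f$. A monotone extension of $h$ is represented by a function $H_e$ on the side of $K$, and by a function $G_e$ on the flat side. We continue $H_e$ with slope $1$ beyond a fixed small scale.

**Lemma 5.1.** *The map $h$ extends to a homeomorphism of the circle such that $\tilde f\circ h=h\circ f$, $h$ is a $C^\infty$ diffeomorphism on each gap, and $G_e=\varrho*H_e$ near $-\infty$ for every end $e$. Both $h$ and $h^{-1}$ are Hölder continuous.*

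*Proof.* A continuous monotone extension to the flat arcs determines, by pull-back, an extension to all the gaps. By bounded geometry there are $L,c,C$, independent of the extension, such that $c\le H_e(t+L)-H_e(t)\le C$. So $\varrho*H_e$ stays at bounded distance from $H_e$, has slope $\asymp1$, and has bounded higher derivatives.

Use $\varrho*H_e$ to define a new extension near each end. Complete it in the middle of each flat arc by a smooth interpolation depending continuously on the data. The new extensions form an equicontinuous family, so Schauder's theorem gives a fixed point.

By (2.1) and the Koebe principle, the iterate taking a gap of level $j$ to a gap of level $j-1$ has bounded distortion. So the iterate taking a gap of level $n$ to a flat arc has derivative between $C^{-n}$ and $C^n$. The gap and its image under $h$ have length $\lesssim\lambda_0^n$, and $h^{\pm1}$ are Hölder on the flat arcs. Hence $h^{\pm1}$ are uniformly Hölder on the gaps. They are Hölder on the Cantor sets by bounded geometry. ∎

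If a monotone map and its inverse are Hölder, then
$$\iint_{|x-y|<\delta}\Theta(m)\,dx\,dy\lesssim\delta^{\gamma}\tag{5.1}$$
for some $\gamma>0$. This follows from $\int|h(x+s)-h(x)|\,dx\lesssim|s|$ and $|\log m|\lesssim1+|\log|x-y||$.

### Collars

Fix a small $\tau>0$. The *collars* of a cylinder $I$ are the two adjacent arcs of length $\tau|I|$. They lie in gaps, and $\hat I$ denotes their union with $I$. A *rim* is the part of a collar at distance at least $\tau'|I|$ from $I$, for a fixed $\tau'$ which we take as small as needed. When collars are pulled back with bounded distortion we keep the same names.

Let $I$ have level $n$. Join one of its collars to the adjacent cylinder of depth $A2^n$ inside $I$, with $A$ large. By (2.1) and the Koebe principle, this arc is carried with bounded distortion to an arc around an end. The same holds for $\tilde f$. Consequently, *after rescaling, $h$ is bounded in every $C^j$ on rims.*

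In the middle of a deep gap, $h$ has no such bound, because it carries information from all the shallower levels. That information is confined to a small arc.

**Lemma 5.2.** *Let $Z$ be well inside a gap $G$ of level $n$. Let $G'$ be a preimage of $G$ of level $l$, and let $Z'$ be the corresponding preimage of $Z$. Then $|Z'|\lesssim\lambda_0^{l-n}|G'|$, after increasing $\lambda_0<1$ if necessary.*

*Proof.* Let $Z_j$ be $G$ minus the collars of the two adjacent cylinders of depth $A2^j$. These collared cylinders pull back for $2^j$ steps with bounded distortion. At that time the cylinders are comparable to the gap. Hence the preimage of $Z_j$ is well inside that of $Z_{j+C}$, for a suitable constant $C$, and it remains so under further pull-backs.

Thus $Z'$ lies in a nest of at least $c(l-n)-C$ arcs in $G'$, each well inside the next. ∎

### Renormalization

For large $n$ and each critical value $v$, let $V=V^n(v)$ be the cylinder of depth $2^n$ containing $v$. The point $v$ cuts it into two halves of comparable length. The half corresponding to the end $e$ is the image of a cylinder $I_e$ adjacent to $e$.

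Pull $I_e$ back until it first meets one of the $V$'s. It is then contained in that $V$; call it $J_e$. We refer to $I_e$ and its pull-backs before $J_e$ as *floors*. The floors and the $V$'s are disjoint cylinders of level $n$ which cover $K$. The map from $\hat J_e$ to $\hat I_e$ is a diffeomorphism with bounded distortion.

The $2d$ cylinders $J_e$ cover the part of $K$ in the $V$'s. They are separated there by $d$ gaps $G^n_1,\dots,G^n_d$ of level $n$, where $G^n_i$ is the first preimage of $U_i$ to lie in some $V$. Let $Z^n_i\subset G^n_i$ be an arc whose endpoints are in the rims of the two adjacent $J_e$.

### The deviation from linearity

At each critical value $v$, let $H_\pm$ represent $h$ on the two sides, in the coordinate $\log|y-v|$. Put $p_\pm=H_\pm-\mathrm{id}$, and let $m_\pm(a,b)$ be the difference quotients of $H_\pm$.

The *$j$-th window* is the interval of radius $L$ around $\log|V^j(v)|$. Here $L$ is so large that consecutive windows overlap in length at least $1$. For large $j$ define
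$$w_j=\sum_v\iint\Big(\Theta(m_+)+\Theta(m_-)+\big(p_+(a)-p_-(b)\big)^2\Big)da\,db,$$
where $a$ and $b$ range over the $j$-th window. Put $w_j=0$ for the remaining $j$.

By bounded geometry, $p_+-p_-$ and the increments of $H_\pm$ over a window are bounded. Therefore:

(5.2) *The sum of the $w_j$ over any range of levels is at most a constant times the part of $\sum_v\big(R(H_+)+R(H_-)+M(H_+,H_-)\big)$ coming from those windows.*

Here we pass from $|a-b|\le2$ to $|a-b|\le2L$ by Jensen's inequality.

## 6. The entropy balance

The entropy of $h$ may be infinite, so we approxim it at a deep level $N$.

On each $\hat V^N$, replace $h$ by a smooth diffeomorphism which agrees with $h$ in the outer part of the rims and sends $v$ to $\tilde v$. Pull this back to the cylinders $I^N_e$ and their outer collars. On the flat collar of $I^N_e$, interpolate between $h$ and the linear map with the correct derivative at $e$. Then pull back to all the collared floors of level $N$, and leave $h$ unchanged elsewhere. Call the result $h^0$.

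Let $h^1=\tilde f^{-1}\circ h^0\circ f$ off the flat arcs, and $h^1=h^0$ on them. Both maps are $C^6$ diffeomorphisms, since $r_e\ge6$. They differ only on the $V^N$ and in their collars.

We can choose the rescaled replacements within $\varepsilon_N$ of the identity in $C^6$, and within $\varepsilon_N$ of $h$ uniformly, where $\varepsilon_N\lesssim1$. If $w_j\to0$, we can arrange that $\varepsilon_N\to0$. Indeed, the rescaled $h$ then tends to the identity uniformly, and hence in $C^6$ on rims.

As $N\to\infty$, the maps $h^0$ and $h^1$ tend to $h$ uniformly, and they and their inverses are uniformly Hölder. By (5.1), their norms $\|\cdot\|_W$ converge to those of $h$.

Fix $n$, and take $N$ much larger. Let $W$ be one of the arcs $\hat V$, $\hat I_e$, $\hat J_e$, $Z_i$ of level $n$, and let $k$ be one of our maps. Rescale $W$ and $k(W)$ affinely, and cut $k$ off to the identity by a smooth modification which starts in the rims. We write $\mathcal E(k;W)$ for the entropy of the result.

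The cut-offs are independent of $N$. On $\hat V$ we rescale linearly about $v$. On the side of $K$ in $\hat I_e$, we use the root of the cut-off chosen on $\hat V$.

**Proposition 6.1.** *We have $\sum_jw_j<\infty$.*

*Proof.* We write $O(E)$ for errors whose upper limit as $N\to\infty$ is at most $CE$. For now $E$ is a finite constant depending on $n$. There are three steps.

*Step I: the regular part of the dynamics.* After a smooth change supported in the rims, the cut-off of $h^1$ on $\hat V$ is a composition of maps with separated supports, one for each $J_e$ and each $Z_i$ in $V$. Lemmas 4.4 and 4.5 give
$$\sum_V\mathcal E(h^1;\hat V)=\sum_e\mathcal E(h^1;\hat J_e)+\sum_i\mathcal E(h;Z^n_i)+O(E).\tag{6.1}$$
The maps $h^1|\hat J_e$ and $h^0|\hat I_e$ differ by the branches of $f$ and $\tilde f$ between these arcs. So Lemma 4.5 gives
$$\mathcal E(h^1;\hat J_e)=\mathcal E(h^0;\hat I_e)+O(E).\tag{6.2}$$

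*Step II: the singular part.* Apply Lemma 4.1 at the critical values and at the ends, and Proposition 4.3 at each end. For $h$ itself, the error $\eta$ in that proposition vanishes at small scales. So $\eta$ has two sources.

The first is the cut-off at level $n$. Its effect decays exponentially away from that level.

The second is the modification at level $N$. In logarithmic coordinates, it changes $h$ by $O(\varepsilon_N\lambda_0^{N-j})$ at each level $j\le N$. Below level $N$, both sides are the same linear map up to exponentially decaying terms of size $\varepsilon_N$.

We obtain
$$\sum_e\mathcal E(h^0;\hat I_e)\le\sum_V\mathcal E(h^0;\hat V)-c\,\mathcal G_N+O(E)+C\varepsilon_N^2.\tag{6.3}$$
Here $\mathcal G_N$ is the sum of the terms $R$ and $M$ for the cut-offs of $h^0$ on the $\hat V$. By (5.2) and Fatou's lemma,
$$\liminf_{N\to\infty}\mathcal G_N\gtrsim\sum_{j\ge n+C}w_j.$$

*Step III: the deep level.* Apply Lemma 4.4 at the scale of $V^N$, choosing the cut-offs at level $N$ outside the set where $h^0\ne h^1$. The smooth replacement has entropy $O(\varepsilon_N)$. Hence
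$$\sum_V\mathcal E(h^1;\hat V)\ge\sum_V\mathcal E(h^0;\hat V)+\sum_{V^N}\mathcal E(h^1;\hat V^N)-C\varepsilon_N.\tag{6.4}$$

All these entropies are finite. Combining (6.1)–(6.4), we get
$$c\,\mathcal G_N\le\sum_i\mathcal E(h;Z^n_i)-\sum_{V^N}\mathcal E(h^1;\hat V^N)+O(E)+C\varepsilon_N.\tag{6.5}$$
The first sum is finite and independent of $N$, and the second is nonnegative. Let $N\to\infty$. ∎

We now know that $w_j\to0$, and we can make the errors quadratic. Fix $\lambda<1$ sufficiently close to $1$, and put
$$b_n=\lambda^n+\sum_j\lambda^{|n-j|}\sqrt{w_j}.$$
Then $b_n\to0$.

At level $n$, rescale linearly about each $v$ and $\tilde v$ so that $|V|=1$ and $p_+$ has mean zero on the $n$-th window. Rescale about the ends so that $f$ and $\tilde f$ remain pure powers.

By the Poincaré inequality, the $L^2$ norm of $p_\pm$ on the $j$-th window is $\lesssim\sum\sqrt{w_l}$, where the sum is over $l$ between $j$ and $n$. Split $\hat V\times\hat V$ according to the distances of the two points from $v$. The part at level $j\ge n$ has exponentially small area, while $p_\pm$ grow by $o(1)$ per level. Summing over the levels, and doing the same at the ends, gives
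$$\|h\|_{\hat V}+\|h\|_{\hat I_e}\lesssim b_n.\tag{6.6}$$
On the flat side we have used the formula $G_e=\varrho*H_e$. It also shows that $\|h-\mathrm{id}\|_{C^6}\lesssim b_n$ on the flat rim of $I_e$.

Next we compare inverse branches. Let $W$ be an arc of rescaled length $\asymp1$ in some $\hat V$ or $\hat I_e$. Let $g_i:W\to W_i$, for $0\le i\le k$, be successive inverse branches of $f$ to which the Koebe principle applies. Assume the same for the corresponding branches $\tilde g_i$ of $\tilde f$.

Let $\theta_i$ be the ratio of $|W_i|$ to its distance from the critical values, plus the same ratio for $h(W_i)$. Assign to $i$ the index $j$ of a window meeting $W_i$, or $j=0$ if there is none.

**Lemma 6.2.** *Suppose that, for every $j$, the sum of $\theta_i^2$ over the $i<k$ of index $j$ is $\lesssim\lambda_0^{|n-j|}$. Then $\|Sg_k-S\tilde g_k\|_{C^6(W)}\lesssim b_n$.*

*Proof.* Put $\delta_i=\|Sg_i-S\tilde g_i\|_{C^6}$. Near a critical value $v$, put $\xi_i=\log|g_i-v|$. The chain rule gives
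$$Sg_{i+1}-Sg_i=\tfrac12(1-r_e^{-2})(\xi_i')^2.$$
Away from the critical values this difference is $O(\theta_i^2)$. Those terms contribute $O(\lambda_0^n)$ in total.

Put $u=\tilde\xi_i-\xi_i$, and let $\bar u$ be its mean. We claim that
$$\|u'\|_{C^6}\lesssim\|u-\bar u\|_{L^2}+\theta_i\delta_i.\tag{6.7}$$
The derivatives $\xi_i'$ and $\tilde\xi_i'$ have bounded distortion, and each bounds its own higher derivatives. If one is much larger than the other, (6.7) is immediate. Otherwise, subtract the equation
$$\xi_i'''=\xi_i'\Big(Sg_i+\tfrac12\xi_i'^2\Big)+\tfrac32\,\xi_i''^2/\xi_i'$$
from its analogue for $\tilde\xi_i$. This gives a linear equation for $u'$ with bounded coefficients and forcing term $O(\theta_i\delta_i)$, and (6.7) follows.

The conjugacy equation reads $\tilde\xi_i\circ h=H_\pm\circ\xi_i$. Hence $u=p_\pm\circ\xi_i+(\tilde\xi_i-\tilde\xi_i\circ h)$. By (6.6),
$$\|u-\bar u\|_{L^2}\lesssim\sqrt{\omega_i}+\theta_ib_n,\qquad\omega_i=\iint_{\xi_i(W)\times\xi_i(W)}(m_\pm-1)^2\,da\,db.$$
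Therefore
$$\delta_{i+1}\le\delta_i+C\big(\theta_i\sqrt{\omega_i}+\theta_i^2b_n+\theta_i^2\delta_i\big).$$

The $W_i$ have bounded multiplicity. So the sum of the $\omega_i$ of index $j$ is $\lesssim\sum_{|l-j|\le C}w_l$. The Cauchy–Schwarz inequality gives $\sum\theta_i\sqrt{\omega_i}\lesssim b_n$. Since $\sum\theta_i^2\lesssim1$, Gronwall's lemma finishes the proof. ∎

By bounded multiplicity, the $\theta_i$ of a given index have bounded sum. So the hypothesis holds whenever $\theta_i\lesssim\lambda_0^{|n-j|}$. This is the case for three kinds of branches.

- The pull-backs of $\hat I_e$ along the floors, up to $\hat J_e$. These arcs have level $n$ and index $j\le n+C$.
- The branches from an arc around an end to a collar in $\hat V$, described in §5. The reason is the same.
- All the pull-backs of a slight enlargement of $Z^n_i$. Such an arc lies in a gap of some level $l\ge\max(n,j)-C$. By Lemma 5.2, $\theta_i\lesssim\lambda_0^{l-n}\lambda_0^{l-j}\lesssim\lambda_0^{|n-j|}$.

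In each case the rescaled maps $g_k$ and $\tilde g_k$ are $O(b_n)$-close in $C^6$, after composing one of them with a Möbius map. When $W_k$ is an arc of length $\asymp1$ in $\hat V$, that Möbius map is $O(b_n)$-close to the identity, by (6.6) at both ends of the branch. In particular,
$$\|h-\mathrm{id}\|_{C^6}\lesssim b_n\quad\text{on all the rims in }\hat V\text{ and }\hat I_e.\tag{6.8}$$

**Proposition 6.3.** *For all large $n$ we have $\sum_{j\ge n}w_j\lesssim b_n^2$.*

*Proof.* We repeat the proof of Proposition 6.1, with cut-offs of the form $\mathrm{id}+\chi\,(k-\mathrm{id})$.

By (6.6), (6.8) and Lemma 6.2, the errors in (6.1) and (6.2) are $O(b_n^2)$. The part of $\eta$ due to the cut-off at level $n$ is $O(b_n)$, together with its derivatives, and it decays exponentially away from that level. So (6.5) holds with $E=b_n^2$, and now $\varepsilon_N\to0$. It remains to show that the first sum in (6.5) is cancelled by the second.

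Let $Z'_i\subset G^N_i$ be the preimage of $Z^n_i$. For large $N$ it lies in $Z^N_i$, where $h^1=h$ away from the collars. Replace $h^1$ on the arcs $Z^N_i$, one at a time, by smooth maps that are $o(1)$-close to the identity. Lemma 4.4, the positivity of $\mathcal E$ and (4.2) give
$$\sum_{V^N}\mathcal E(h^1;\hat V^N)\ge\sum_iD_{Z'_i}(h)-o(1).\tag{6.9}$$

Let $k$ be the cut-off of $h$ on $Z^n_i$, chosen to agree with $h$ on all of that arc. By Lemma 6.2, up to Möbius changes of coordinates, $h|Z'_i$ is the restriction to $W=\phi(Z^n_i)$ of
$$k'=\tilde\phi\circ k\circ\phi^{-1},$$
where $\phi$ is bounded and $\|\tilde\phi-\phi\|_{C^6}\lesssim b_n$. These bounds are uniform in $N$.

The map $k'$ is $O(b_n)$-close to the identity in $L^2$, and in $C^6$ near the complement of $W$. Apply Lemma 4.1 to $W$ and its complement. The entropy of the complement is $O(b_n^2)$ by (4.3), and the term $M$ is $O(b_n^2)$ because $B_\Delta(z)\lesssim z^2$. Together with Lemma 4.5, this gives
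$$D_{Z'_i}(h)\ge\mathcal E(k')-Cb_n^2\ge\mathcal E(h;Z^n_i)-Cb_n^2.$$

Insert this and (6.9) into (6.5), and let $N\to\infty$. The terms $w_j$ with $n\le j<n+C$ are $\lesssim b_n^2$ by definition. ∎

## 7. Proof of Theorem 1.1

We first show that $w_j$ decays exponentially. By Proposition 6.3 and the Cauchy–Schwarz inequality, for $n\ge n_1$ we have
$$\sum_{j\ge n}w_j\lesssim\lambda^{2n}+\sum_j\lambda^{|n-j|}w_j.$$
Let $\varepsilon>0$ be small and $N$ large, and put $a_j=e^{\varepsilon\min(j,N)}$. Multiply by $a_n$ and sum over $n_1\le n\le N$. This gives
$$\frac1\varepsilon\sum_{j\ge n_1+1/\varepsilon}a_jw_j\le C+C\sum_ja_jw_j,$$
with $C$ independent of $\varepsilon$ and $N$. The sums are finite by Proposition 6.1. Fix $\varepsilon<1/2C$, absorb the tail of the right-hand side, and let $N\to\infty$. We obtain $\sum e^{\varepsilon j}w_j<\infty$.

So $b_n$ decays exponentially. By (6.6) and monotonicity, the rescaled $h$ is exponentially close to the identity in the uniform norm on each $\hat V^n$ and $\hat I^n_e$.

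Let $x\in K$, and let $W_n$ be the floor, or the cylinder $V^n$, of level $n$ that contains $x$. These arcs are nested, and consecutive ones have comparable lengths. By Lemma 6.2 there are Möbius maps $M_n$, with bounded distortion on $W_n$, such that
$$|h-M_n|\lesssim\lambda_1^n|h(W_n)|\quad\text{on }W_n,$$
for some $\lambda_1<1$.

Comparing $M_n$ and $M_{n+1}$ on $W_{n+1}$, we see that their nonlinearities $M''/M'$ at $x$ differ by $O(\lambda_1^n/|W_n|)$. Hence
$$|W_n|\,\Big|\frac{M_n''(x)}{M_n'(x)}\Big|\lesssim\sum_{j\le n}\frac{|W_n|}{|W_j|}\lambda_1^j\lesssim\lambda_2^n$$
for some $\lambda_2<1$. Thus $h$ is exponentially close to an affine map on $W_n$, relative to $|h(W_n)|$. The slopes $|h(W_n)|/|W_n|$ therefore converge exponentially fast, uniformly in $x$, to a limit $h'(x)\asymp1$.

Let $x,y\in K$ be close, and let $n$ be the last level at which they lie in the same $W_n$. They are separated by a gap of level $n$, so $|x-y|\asymp|W_n|\ge C^{-n}$. For some $\alpha>0$ it follows that
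$$|h'(x)-h'(y)|\lesssim|x-y|^\alpha,\qquad|h(y)-h(x)-h'(x)(y-x)|\lesssim|x-y|^{1+\alpha}.$$

Extend $h|K$ to each gap by cubic interpolation of these values and derivatives. By the two estimates, the extension is $C^{1+\alpha}$, and it has positive derivative on all but finitely many gaps. On the remaining gaps we use any smooth increasing interpolation with the same boundary data. The result is a $C^{1+\alpha}$ diffeomorphism of the circle which extends the conjugacy. ∎
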